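\documentclass[12pt]{amsart}
\usepackage[hmargin=27mm,top=24mm,bottom=24mm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Number and spacing of sign changes]{The number and spacing of the sign changes of the partial sums of a random multiplicative function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, almost surely, the partial sums of a Rademacher random multiplicative function change sign $\sqrt x(\log x)^{o(1)}$ times up to $x$, that the maximal order of this number is $\sqrt x(\log\log x)^{3/4+o(1)}$, and that the longest intervals without a sign change have the form $[x,x\exp((\log\log x)^{4/7+o(1)})]$.
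\end{abstract}
\maketitle

\section{Introduction}

It is classical that the partial sums of the M\"obius function change sign infinitely often. Much less is known about how many sign changes there are, or how far apart they can be. We study these two questions in the random model of Wintner \cite{Wi}. Let $(f(p))_{p\text{ prime}}$ be independent uniform signs, extend $f$ multiplicatively to the squarefree integers, and put $f(n)=0$ otherwise. Write
\[
\mc M(x)=\sum_{n\le x}f(n),\qquad F(s)=\sum_{n\ge1}\frac{f(n)}{n^s},
\]
and let $V(x)$ be the number of sign changes in $(\mc M(n))_{n\le x}$ after the zeros are deleted.

The size of $\mc M$ is now well understood. Harper \cite{H1} showed that $\EE|\mc M(x)|\asymp\sqrt x(\log\log x)^{-1/4}$. His lower bound \cite{H2} and the upper bounds of Durkan--Pearce-Crump \cite{DP} and Verreault \cite{Ve} give the almost sure maximal order $\sqrt x(\log\log x)^{1/4+o(1)}$; see also Buraczewski--Iksanov \cite{BI}. As for sign changes, Aymone, Heap and Zhao \cite{AHZ} proved that $V(x)\to\infty$ almost surely. This was made quantitative by Geis--Hiary \cite{GH}, by Klurman--Lamzouri--Munsch \cite{KLM}, and most recently by Gou--Xu \cite{GX}, who obtained $V(x)\gg\log\log x$ almost surely. On average, Aymone \cite{Ay} proved that $\EE V(x)\gg(\log x)(\log\log x)^{-1/2-\epsilon}$.

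\begin{theorem}\label{T1}
Let $f$ be a Rademacher random multiplicative function and $\epsilon>0$. Almost surely, for all large $x$,
\[
\sqrt x\exp\big(-(\log\log x)^{10/13+\epsilon}\big)\le V(x)\le\sqrt x(\log\log x)^{3/4+\epsilon},
\]
and $V(x)\ge\sqrt x(\log\log x)^{3/4-\epsilon}$ for arbitrarily large $x$. The same holds for the number of integers $n\le x$ with $\mc M(n)=0$.
\end{theorem}

In particular $V(x)=\sqrt x(\log x)^{o(1)}$ almost surely. This is false for the simple random walk. By Chung and Hunt \cite{CH}, its number of zeros has maximal order $\sqrt{x\log\log x}$ and falls below $\sqrt x/\log x$ infinitely often.

The proof in \cite{AHZ} contrasts the vanishing of $F$ at $1/2$ with its unboundedness near other points of the critical line. We use a local form of this contrast. Put
\[
g(v)=e^{-v/2}\mc M(e^v),
\]
and consider a window of length $T$ near $v=e^\ell$, with $\ell^{1/2}\le T\le\ell$. We show that on every such window a smoothly weighted integral of $g$ is at most $\ell^{1/4+o(1)}T^{-1/2}$, while the integral of $|g|$ is at least $\ell^{-3/4-o(1)}T^{5/4}$. The two bounds cross at $T=\ell^{4/7}$, and this turns out to be the true threshold.

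\begin{theorem}\label{T2}
Let $f$ be a Rademacher random multiplicative function and $\epsilon>0$. The following hold almost surely.
\begin{enumerate}
\item[(i)] For all large $x$, $\mc M$ takes both signs in $[x,x\exp((\log\log x)^{4/7+\epsilon})]$.
\item[(ii)] For arbitrarily large $x$, $\mc M$ is positive throughout $[x,x\exp((\log\log x)^{4/7-\epsilon})]$. The same is true with negative in place of positive.
\item[(iii)] If $\lambda$ is real and $\int_1^\infty|\lambda(y)|y^{-3/2}dy<\infty$, then for all large $x$, $\mc M+\lambda$ takes both signs in $[x,x\exp((\log\log x)^{3/5+\epsilon})]$.
\end{enumerate}
\end{theorem}

Part (iii) localises \cite[Theorem 1.2]{AHZ}. The exponents $3/4$ and $4/7$ are optimal. We do not know whether $10/13$ is; see Section \ref{S4}.

Several ingredients come from earlier work. Conditioning on small primes and passing to critical multiplicative chaos by Parseval's identity follows Harper \cite{H1,H2}. Kahane's inequality was applied to random Euler products by Gorodetsky and Wong \cite{GW}, and a related Gaussian comparison appears in Leung \cite{Le}. The martingale in Lemma \ref{upper} is a variant of those in \cite{LTW,Ca,DP,Ve}, and Lemma \ref{mass}(e) reflects the short interval transition studied in \cite{HSX}. Lemma \ref{loc} uses Berman's method of local nondeterminism \cite{Be}. For stationary Gaussian processes, the effect of a spectral zero on long intervals of constant sign is studied in \cite{FFN}.

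\section{Proof of the bounds for all large $x$}

In what follows $p$ is a prime, $\ell$ is a large integer and $U=e^\ell$. All intervals on which we study $g$ start in $[U,4U]$. A statement holds \emph{eventually} if almost surely it holds for all large $\ell$, and we use the Borel--Cantelli lemma without comment. We write $X\lesssim Y$ if, for each $\epsilon>0$, eventually $X\le\ell^\epsilon Y$. An estimate involving $A$ is asserted for every fixed $A$. Dyadic intervals are those of the form $[m2^{-n},(m+1)2^{-n}]$.

By Lau, Tenenbaum and Wu \cite[Lemma 2.3]{LTW}, for each $A$ there is $c>0$ such that, almost surely, $\mc M$ varies by $O(\sqrt{x_n}(\log x_n)^{-A})$ between consecutive points $x_n=\lfloor\exp(n^c)\rfloor$. Their main theorem implies $g(v)\ll v$. Hence there is $B=B(A)$ such that eventually
\begin{equation}\label{ltw}
|g(v)-g(v')|\le U^{-A}\qquad(|v-v'|\le U^{-B}).
\end{equation}
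We use Huxley's theorem \cite{Hu} that $[P,P+H]$ contains $\gg H/\log P$ primes for large $P$ and $P^{0.59}\le H\le P$. We also use Heath-Brown's bound \cite{HB}, $\sum_{p_n\le x}(p_{n+1}-p_n)^2\ll x^{23/18+\epsilon}$.

For a real measure $\nu$ we write $\nu(g)=\int g\,d\nu$, $\hat\nu(t)=\int e^{\ii tv}d\nu(v)$, and $\|\nu\|$ for the total variation. Functions are identified with measures. Given $h>0$, let $I_m=[mc_0/h,(m+1)c_0/h]$ for $m\in\mathbb Z$, where $c_0$ is a small absolute constant. If $\nu$ is supported on an interval of length $h$ and $2\le\alpha\le3$, then
\begin{equation}\label{samp}
\sum_m|I_m|\max_{I_m}|\hat\nu|^2\ll\int|\hat\nu|^2,\qquad
\int\frac{|\hat\nu(t)|^2dt}{(1+h|t|)^\alpha}\ll\sum_m\frac{|I_m|\min_{I_m}|\hat\nu|^2}{(1+|m|)^\alpha}.
\end{equation}
Indeed, after translating $\nu$, the derivative $\hat\nu'$ is the convolution of $\hat\nu$ with $h^2k(ht)$ for a fixed Schwartz function $k$. So its $L^2$ norm, with or without the weight, is $O(h)$ times that of $\hat\nu$. Now use $\max_I|\hat\nu|^2\le2\min_I|\hat\nu|^2+2|I|\int_I|\hat\nu'|^2$.

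\subsection{Some results for random Euler products}
Let $y_j=\exp(e^j)$ and $\sigma_j=e^{-j}$, and let $\mc F_j$ be generated by $(f(p))_{p\le y_j}$. Define
\[
Z_j(t)=\prod_{p\le y_j}\frac{|1+f(p)p^{-1/2-\ii t}|^2}{1+1/p},\qquad
Z_j^*(t)=\frac{|F(1/2+\sigma_j+\ii t)|^2}{\prod_p(1+p^{-1-2\sigma_j})}.
\]
These are even functions with mean $1$, and both denominators have order $e^j$. Let $\mu_j$ and $\mu_j^*$ be the measures with these densities. A \emph{cell of order $i\ge0$} is an interval $I=[me^{-i},(m+1)e^{-i}]$ with $m\ge0$ an integer. Its left endpoint is denoted by $t_I$.

The prime number theorem gives
\begin{equation}\label{pnt}
\sum_{y<p\le z}p^{-1-\ii\tau}=\int_{\log y}^{\log z}e^{-\ii\tau w}\frac{dw}w+O\big((1+|\tau|)e^{-c\sqrt{\log y}}\big).
\end{equation}
In particular the sum is $O(\log\log(10+|\tau|))$ when $|\tau|\log y\ge1$. For bounded real $r$, independence gives
\begin{equation}\label{mom}
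\EE Z_j(t)^r\asymp\exp\Big((r^2-r)\sum_{p\le y_j}\frac{1+\cos(2t\log p)}p\Big).
\end{equation}
The last sum is at least $j-O(\log\log(10+|t|))$, with equality for $|t|\ge1$.

The derivative of $\log Z_i$ is $O(e^i)$ plus a Rademacher sum of variance $O(e^{2i})$. By the inequalities of Hoeffding and Jensen, the oscillation of $\log Z_i$ on a cell of order $i$ has bounded exponential moments of every order. So does $\log(Z_{i+1}(t)/Z_i(t))$. Thus, for fixed $C$, almost surely
\begin{equation}\label{osc}
Z_{i'}(t')=\ell^{o(1)}Z_i(t)\qquad(e^i,|t|\le\ell^C,\ |i-i'|\ll1,\ |t-t'|\ll e^{-i}).
\end{equation}

\begin{lemma}\label{chaos}
Let $I$ be a cell of order $i$, $n=j-i\ge1$, $Z\in\{Z_j,Z_j^*\}$ and $\beta\in\{1/2,1\}$. Put $w_1=n^{-1/2}$ and $w_{1/2}=e^{-n/4}$. Fix $q<1$, and suppose that $t_I>0$ if $q<0$. Then
\[
\EE\Big(e^i\int_I(Z/Z_i)^\beta\Big)^q\ll(\log(10+t_I))^{O(1)}w_\beta^q.
\]
\end{lemma}

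\begin{proof}
We have $\log(Z/Z_i)=X-\frac12\Var X+O(1)$, where $X(t)=2\sum_pc_pf(p)\cos(t\log p)$ with deterministic $|c_p|\le p^{-1/2}$. If $t_I>0$, then \eqref{pnt} gives, on $I$,
\[
\EE X(t)X(t')=2\min\Big(n,\log\frac{e^{-i}}{|t-t'|}\Big)+O(\log\log(10+t_I)).
\]
If $t_I=0$, this holds with $\ge$.

Regard $\Psi=(\int_Ie^{\beta X-\frac\beta2\Var X})^q$ as a function of real variables $f(p)$. Then $|\partial_p^m\Psi|\ll|c_p|^m\Psi$ for $m\le3$. By Taylor's formula, replacing one $f(p)$ by a standard Gaussian multiplies $\EE\Psi$ by $\exp(O(p^{-3/2}))$. We may therefore assume that $X$ is Gaussian.

Let $Y_n$ be the centred Gaussian field with covariance $\int_0^nk(e^w(t-t'))dw$, where $k$ is smooth, non-negative, positive definite, supported in $[-1,1]$, and $k(0)=1$. Kahane's inequality \cite{Ka} says that, for convex $\Phi$, $\EE\Phi(\int e^{X-\frac12\Var X})$ increases when the covariance of $X$ increases pointwise. We compare $\beta X$ with a rescaling of $\sqrt2\beta Y_n$, absorbing the error in the covariance by an independent Gaussian constant. This reduces the lemma to $\sup_n\EE\mc W_n^q<\infty$, where
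\[
\mc W_n=w_\beta^{-1}\int_0^1e^{\sqrt2\beta Y_n(t)-\beta n}dt.
\]
It is known that $\mc W_n$ converges in probability to a strictly positive limit and has bounded moments of each order $0<q<1$. For $\beta=1/2$ see \cite{Ka}, and for $\beta=1$ see \cite[Theorem 5 and Corollary 6]{DRSV}.

It remains to treat $q<0$. Choose $c>0$ with $\PP(\mc W_n\ge c)\ge1/2$ for all $n$. For large $w$ let $m=\lceil2\log w\rceil$. Outside an event of probability $O(e^{-c'w^2/\log w})$ we have $\sup_{[0,1]}|Y_{\min(m,n)}|\le w$. If $n>m$, then $Y_n-Y_m$ restricts to independent rescaled copies of $Y_{n-m}$ on $\gg w^2$ intervals of length $e^{-m}$. Except with probability $e^{-c'w^2}$, one of these has $\mc W_{n-m}\ge c$. In either case $\PP(\mc W_n<e^{-3w})\ll e^{-c'w^2/\log w}$, which suffices.
\end{proof}

\begin{lemma}\label{mass}
Fix $C,\epsilon>0$. The following hold eventually, uniformly for $\ell/40\le j\le\ell+2$ and $e^i\le\ell^C$.
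\begin{enumerate}
\item[(a)] If $I\subset[0,\ell^C]$ is an interval, $|I|\asymp e^{-i}$ and $t\in I$, then $\mu_j^*(I)\gtrsim\ell^{-1/2}e^{-i}Z_i(t)$.
\item[(b)] $Z_i(0)=\ell^{o(1)}e^{-2i}$ and $\mu_j([0,e^{-i}])\lesssim\ell^{-1/2}e^{-3i}$.
\item[(c)] If $H\in[1,\ell^C]$ is a power of $2$, then at least $\ell^{-\epsilon}He^{3i/4}$ cells $I$ of order $i$ meeting $[H,2H]$ have $\mu_j^*(I)\ge\ell^{-1/2-\epsilon}e^{-i}$.
\item[(d)] If $h=\ell$, or $h\in[1/U,1]$ is a power of $2$, then $\mu_j^*(I_m)\ge\ell^{-O(1)}(1+|m|)^{-1/10}|I_m|$ for all $m$.
\item[(e)] If $h\in[1/U,\exp(-\ell^{3/5})]$ is a power of $2$ and $|m|\le\ell^C$, then $\mu_j(I_m)$ and $\mu_j^*(I_m)$ are $\ell^{o(1)}|I_m|$.
\item[(f)] If $U^{-2}\le h\le1$ and $\mu\in\{\mu_j,\mu_j^*\}$, then $\int\min(h^2,t^{-2})d\mu\le\ell^4h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The interval contains a cell of order $i+O(1)$ avoiding $0$. There are only $\ell^{O(1)}$ such cells. Apply Lemma \ref{chaos} with $-q$ large, and then \eqref{osc}.

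(b) By Hoeffding's inequality, almost surely
\[
\log Z_i(0)=2\sum_{p\le y_i}\frac{f(p)}{\sqrt p}-2i+O(1)=-2i+o(i).
\]
The square root of $e^i\int_0^{e^{-i}}Z_j/Z_i$ is a supermartingale in $j$. By the maximal inequality and Lemma \ref{chaos}, this normalised integral exceeds $2^{(\epsilon-1/2)n}$ for some $j\ge2^n/40$ with probability $O(2^{-\epsilon n/2})$. Sum over $i\ll n$ and over $n$, and take $2^n\le\ell<2^{n+1}$.

(c) Lemma \ref{chaos}, applied to cells of order $0$ with $-q$ large, gives $\int_H^{2H}Z_i^{1/2}\gtrsim He^{-i/4}$. Fix a small $\gamma>0$. By \eqref{mom} and Markov's inequality along $\ell=2^n$,
\[
\int_H^{2H}Z_i^{1/2\pm\gamma}\lesssim He^{-i/4}\ell^{C\gamma^2}.
\]
So the set where $|\log Z_i|>2C\gamma\log\ell$ contributes negligibly to $\int Z_i^{1/2}$. Its complement in $[H,2H]$ thus has measure $\gtrsim\ell^{-C\gamma}He^{-i/4}$. Apply (a) to the cells that meet this complement.

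(d) For $m\ge0$, a positive proportion of $I_m$ is a union of cells avoiding $0$, of a common order $O(\log\ell)$. Lemma \ref{chaos}, \eqref{mom} and the moment bound for the oscillation of $\log Z_i$ give, by Jensen and Cauchy--Schwarz,
\[
\EE(\mu_j^*(I_m)/|I_m|)^{-20}\ll(\ell\log(2+m))^{O(1)}.
\]
Use Markov's inequality and sum over $m$, $h$ and $j$.

(e) Let $m\ge0$ and $I=I_m\setminus[0,1]$. The omitted part is negligible by a first moment bound. For $Z=Z_j$ or $Z_j^*$, let $Z^{(n)}$ be the partial product over $p\le y_n$ when $n<j$, and let $Z^{(j)}=Z$. Put $Y=Z^{(n+1)}/Z^{(n)}$ and $D_n=|I|^{-1}\int_IZ^{(n)}(Y-1)$.

For $n_0=\lceil2\log\log\ell\rceil$, Jensen's inequality shows that every fixed positive or negative moment of $|I|^{-1}\int_IZ^{(n_0)}$ is at most $(\log\ell)^{O(1)}$. It therefore suffices to prove $\EE|D_n|\ll\ell^{-A}$ for $n_0\le n<j$. We have
\[
\operatorname{Cov}(Y(t),Y(t'))\ll|K(t-t')|+|K(t+t')|+1/y_n,
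\]
where $K(\tau)$ is the sum of $p^{-1-\ii\tau}$, or of $p^{-1-2\sigma_j-\ii\tau}$, over the primes occurring in $Y$.

Suppose that $n\le3\log\ell$. By the Montgomery--Vaughan mean value theorem, $K$ has mean square $O(1/y_n+1/|I|)$ on any interval of length $|I|$. Since $\EE Z^{(n)}(t)^2\le\ell^{O(1)}$, we get $\EE D_n^2\ll\ell^{-A}$.

Suppose that $n>3\log\ell$. Then \eqref{pnt} gives $K(\tau)\ll(1+e^n|\tau|)^{-1}+U^{-A}$. Hence the part of $D_n$ where $Z^{(n)}\le e^n|I|^{1/2}$ has second moment $O(\ell|I|^{-1/2})$. With $\gamma=\ell^{-1/2}$, the computation in \eqref{mom} bounds the first moment of the rest by
\[
2(e^n|I|^{1/2})^{-\gamma}\max_{t\in I}\EE Z^{(n)}(t)^{1+\gamma}\le\ell^{O(1)}|I|^{-\gamma/2}\ll\ell^{-A}.
\]

(f) The integral has mean $O(h)$. Apply Markov's inequality for $h$ a power of $2$.
\end{proof}

\subsection{Some results for the partial sums}
We begin with upper bounds. Fix a smooth $0\le\phi\le1$, supported in $[0,1]$ and equal to $1$ on $[1/4,3/4]$.

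\begin{lemma}\label{upper}
Fix $C,\epsilon>0$. The following hold eventually.
\begin{enumerate}
\item[(a)] If $U^{-2}\le h\le1$ and $|v-v'|\le h$, then $|g(v)-g(v')|\le\ell^3\sqrt h$.
\item[(b)] Uniformly for integers $u$ and $D\in[\ell^{1/2},\ell]$, we have $|\int\phi(\frac{v-u}D)g(v)dv|\lesssim\ell^{1/4}D^{-1/2}$.
\item[(c)] Cut a dyadic interval of length $h\in[1/U,\exp(-\ell^{3/5})]$ into at most $\ell^C$ dyadic pieces of length $h'$. Then the oscillation of $g$ exceeds $\ell^\epsilon\sqrt{h'}$ on fewer than $\ell^2$ pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=U^{-B(3)}$, $m=\lceil U^{10}/\eta\rceil$ and $j_0=\ell-\lceil2\log\ell\rceil$. For each $j_0<j\le\ell+2$, distribute the primes of $(y_{j-1},y_j]$ cyclically among $m$ classes. Order all the classes, those with smaller $j$ first. For a class $\mc C$, define $g_{\mc C}$ and $Z_{\mc C}$ like $g$ and $Z_j$, using only the primes up to $y_{j_0}$ and those in earlier classes. Put
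\[
G(v)=\sum_{\mc C}\sum_{p\in\mc C}\frac{f(p)}{\sqrt p}g_{\mc C}(v-\log p),\qquad\tilde g(v)=\frac1\eta\int_v^{v+\eta}G.
\]
The integers omitted from $G$ are $y_{j_0}$-smooth or have two prime factors in one class. The number of $y$-smooth integers up to $x$ is $O(x^{1-1/(2\log y)})$ \cite[Theorem III.5.1]{Te}. So $\EE(g(v)-G(v))^2\ll\ell/m$ on $[U,5U]$. By Cauchy--Schwarz and \eqref{ltw}, eventually $|g-\tilde g|\le U^{-2}$ throughout our range.

Now $\nu(\tilde g)$ is the final value of a martingale indexed by the classes. Its increments have the form $\sum_{p\in\mc C}f(p)p^{-1/2}\psi(\log p)$, where $\psi$ is a convolution of $\nu$, $g_{\mc C}$ and the averaging kernel. By Brun--Titchmarsh, the $p\in\mc C$ with $\log p$ in an interval of length $\eta$ satisfy $\sum1/p\ll\eta/(me^j)$. So Sobolev's inequality and Plancherel's theorem give
\[
\sum_{p\in\mc C}\frac{\psi(\log p)^2}p\ll\frac1{me^j}\int(\psi^2+\eta^2\psi'^2)\ll\frac1m\int\frac{|\hat\nu(t)|^2Z_{\mc C}(t)}{1+t^2}dt.
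\]
Let $d\bar\mu=m^{-1}\sum_{\mc C}Z_{\mc C}\,dt$ and $\bar Q(\nu)=\int|\hat\nu|^2(1+t^2)^{-1}d\bar\mu$. The exponential supermartingale gives, for deterministic $\nu$, $z$ and $R$,
\begin{equation}\label{azuma}
\PP\big(|\nu(\tilde g)|\ge z,\ \bar Q(\nu)\le R\big)\le2e^{-cz^2/R}.
\end{equation}
Given $\mc F_{j-1}$, the $L^r$ norm of $Z_{\mc C}(t)$ is $O_r(Z_{j-1}(t))$. Minkowski's inequality then yields $\PP(\bar\mu(I)>\ell^\epsilon\max_j\mu_{j-1}(I))\ll\ell^{-A}$ for every interval $I$. Hence $\bar\mu$ satisfies the upper bounds in Lemma \ref{mass}(b) and (e). It satisfies (f) by the same first moment bound as before.

For (a), it suffices by \eqref{ltw} to consider $U^{O(1)}$ increments. Each has $\bar Q\ll\ell^4h$ by (f), so \eqref{azuma} applies. For (b), the rapid decay of $\hat\phi$ and Lemma \ref{mass}(b),(f) give $\bar Q\lesssim\ell^{-1/2}D^{-1}$, and we apply \eqref{azuma} to the $O(\ell U)$ pairs $(u,D)$.

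For (c), suppose that $\ell^2$ pieces are exceptional. By (a), each contains an interval, with endpoints on a grid of mesh $\ell^{-10}h'$, across which $g$ changes by at least $\frac12\ell^\epsilon\sqrt{h'}$. Let $\chi$ be $\pm1$ on each of these intervals and $0$ elsewhere, with signs such that $\nu=\chi'$ has $\nu(g)\ge\frac12\ell^{2+\epsilon}\sqrt{h'}$. We have $|\hat\nu|=|t\hat\chi|\le2\ell^2$. By \eqref{samp} and (e), the range $|t|\le\ell^{10}/h'$ contributes $\lesssim\|\chi\|_2^2\le\ell^2h'$ to $\bar Q(\nu)$. By (f), the rest contributes at most $h'$. So \eqref{azuma} gives probability at most $\exp(-\ell^{2+\epsilon})$ for each of the $\exp(O(\ell^2\log\ell))$ possible $\chi$.
\end{proof}

For lower bounds we use only the large primes. Let $u\in[U,4U]$ be an integer, put $x=e^u$, and let $\mc G_u$ be generated by $(f(p))_{p\le x^{0.95}}$. On $[u,u+\ell^3]$, $g$ is the sum of a $\mc G_u$-measurable function and
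\[
\sum_{p>x^{0.95}}f(p)a_p(v),\qquad a_p(v)=e^{-v/2}\mc M(e^v/p).
\]
The $a_p$ are $\mc G_u$-measurable, satisfy $|a_p|\le x^{-0.44}$, and vanish for $p>x^{1.01}$. For $\nu$ supported in this window, put $Q(\nu)=\sum_{p>x^{0.95}}\nu(a_p)^2$.

Suppose that $\Psi(X)=\int e^{\ii\nu(X)}d\Pi(\nu)$, where $\Pi$ is a finite measure carried by those $\nu$ with $\|\nu\|\le x^{0.4}$. Since $|\cos\theta|\le e^{-\theta^2/2}$ for $|\theta|\le1$,
\begin{equation}\label{char}
|\EE(\Psi(g)\mid\mc G_u)|\le\int e^{-Q(\nu)/2}d|\Pi|(\nu).
\end{equation}
In particular, if $\Pi\ge0$ and $\Gamma$ is a centred Gaussian process with $\Var\nu(\Gamma)\le Q(\nu)+1$ for $\Pi$-almost all $\nu$, then
\begin{equation}\label{comp}
|\EE(\Psi(g)\mid\mc G_u)|\le2\,\EE\Psi(\Gamma).
\end{equation}
As $Q$ is $\mc G_u$-measurable, in using these bounds we may assume any property of $Q$ that holds eventually.

\begin{lemma}\label{var}
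The following hold eventually, uniformly in $u$ and $\nu$.
\begin{enumerate}
\item[(a)] With $j=\ell-\lceil3\log\log\ell\rceil$, we have $Q(\nu)+\ell^{-A}\|\nu\|^2\gtrsim\int|\hat\nu|^2(1+t^2)^{-1}d\mu_j^*$.
\item[(b)] Let $\nu$ be supported on an interval $J$ of length $h$, and let $\mathbf B$ be a Brownian motion that vanishes at the left endpoint of $J$. Then
\[
Q(\nu)+\ell^{-A}h\|\nu\|^2\gtrsim\kappa\Var\nu(\mathbf B),
\]
with $\kappa=\ell^{-1/2}$ if $h=1$, and with $\kappa=1$ if $h$ is as in Lemma \ref{mass}(e) and $\nu$ has total mass $0$.
\item[(c)] Let $\nu$ be supported on an interval of length $h$, with $h$ as in Lemma \ref{mass}(d). Let $b$ be a translate of a fixed smooth compactly supported function dilated by $d\le h$. Then
\[
Q(\nu)+e^{-\ell^2}\|\nu\|^2\ge\ell^{-O(1)}h(d/h)^{1.1}\nu(b)^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $P\mapsto\nu(a_P)^2$ has total variation $O(x^{-0.88}\|\nu\|^2)$ on $P>x^{0.95}$. Apply Huxley's theorem on intervals of length $x^{0.6}$ and substitute $P=e^{u-w}$. This gives
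\[
Q(\nu)\ge\frac cU\int_{-\infty}^{u/20}\psi(w)^2dw-x^{-1/4}\|\nu\|^2,\qquad\psi(w)=\int g(v-u+w)d\nu(v).
\]
Since $\psi(w)=0$ for $w<-\ell^3$, the first integral is at least
\[
\frac12\int_{\mathbb R}\psi^2e^{-2\sigma_jw}dw-e^{-\sigma_jU/20}\int_{\mathbb R}\psi^2e^{-2\sigma_{j+1}w}dw
\]
for $\ell/2\le j\le\ell$. Put $d\nu_j=e^{\sigma_j(v-u)}d\nu$ and $R_j=\int|\hat\nu_j|^2(1+t^2)^{-1}d\mu_j^*$. By Plancherel's theorem,
\begin{equation}\label{QR}
Q(\nu)\ge ce^{j-\ell}R_j-O\big(\exp(-e^{\ell-j}/20)R_{j+1}\big)-x^{-1/4}\|\nu\|^2.
\end{equation}
Lemma \ref{mass}(f) gives $R_{j+1}\ll\ell^4\|\nu\|^2$, and $R_{j+1}\ll\ell^4h\|\nu\|^2$ in the mass zero case of (b). Also $|\hat\nu_j|\ge|\hat\nu|-O(\sigma_jh\|\nu\|)$ when the support has length $h$. This proves (a), and in the setting of (b) it proves (a) with the error $\ell^{-A}h\|\nu\|^2$.

For (b), apply Lemma \ref{mass}(a) or (e) to the $I_m$ with $|m|\le\ell^{A+1}$, and bound the other terms in \eqref{samp} trivially. The left side of (b) is then $\gtrsim\kappa h^2\int|\hat\nu|^2(1+h|t|)^{-2}dt$. On the other hand, $\Var\nu(\mathbf B)$ is the supremum of $\nu(b)^2$ over $b$ vanishing at the left endpoint with $\int_Jb'^2\le1$. By reflection, such a $b$ extends to $\mathbb R$ with $\int|\hat b|^2(1+h|t|)^2dt\ll h^2$. Parseval and Cauchy--Schwarz now give (b).

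For (c), take $j=\ell-\lceil3\log\ell\rceil$ in \eqref{QR}. By Lemma \ref{mass}(d) and \eqref{samp}, the left side of (c) is at least $\ell^{-O(1)}h^2\int|\hat\nu_j|^2(1+h|t|)^{-2.1}dt$. The Fourier transform of $b(v)e^{-\sigma_j(v-u)}$ is $O(d(1+d|t|)^{-3})$, and we conclude as before.
\end{proof}

\begin{lemma}\label{ball}
Uniformly for integers $u$ and $T\le\ell$, and for unions $E\subset[u,u+T]$ of dyadic intervals of length $1/4$ with $|E|\ge T/8$,
\[
\frac1{|E|}\int_E|g|\gtrsim T^{1/4}\ell^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $N=\lceil\ell^{1+\epsilon}\rceil$. Apply Lemma \ref{mass}(c) with $e^i\asymp T$ and $H\asymp\ell^{1+2\epsilon}T^{-3/4}$, and then Lemma \ref{var}(a). We obtain a measure $\rho$, giving mass $\kappa=\ell^{-1/2-2\epsilon}/(TH^2)$ to each of $N$ cells and none elsewhere, such that $Q(\nu)+\ell^{-A}\|\nu\|^2\ge\int|\hat\nu|^2d\rho$ for all $\nu$. The existence of such a $\rho$ is a property of $Q$.

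Let $\Gamma$ be the stationary Gaussian process with covariance $\int\cos(tv)d\rho(t)$. Put
\[
\varsigma=\tfrac12\sqrt{N\kappa}\gg T^{1/4}\ell^{-3/4-3\epsilon},\qquad\Phi(X)=\frac1{|E|}\int_E\cos(X(v)/\varsigma)dv.
\]
Then $\EE\Phi(\Gamma)=e^{-2}$. As a function of the white noise generating $\Gamma$, $\Phi(\Gamma)$ has squared gradient $\int|\hat\psi|^2d\rho$, where $\psi=1_E\sin(\Gamma/\varsigma)/(\varsigma|E|)$. By \eqref{samp} this is $\ll\kappa T\|\psi\|_2^2\ll1/N$. Gaussian concentration gives $\PP(|\Phi(\Gamma)|>1/4)\le2e^{-cN}$.

For even $k\asymp\ell\log\ell$, \eqref{comp} applies to $\Phi^k$ and yields $\PP(\Phi(g)\ge1/2\mid\mc G_u)\ll2^{-k}$. There are $U^{O(1)}$ choices of $(u,T,E)$, so eventually $\Phi(g)<1/2$ for all of them. Since $|z|\ge1-\cos z$, the mean of $|g|$ on $E$ is then at least $\varsigma/2$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(i) and (iii)}
Let $u$ and $T\in[\ell^{1/2},\ell]$ be integers, and suppose that $\mc M+\lambda$ does not take both signs in $[e^u,e^{u+T}]$. Let $E$ be the middle half of $[u,u+T]$. By Lemmas \ref{ball} and \ref{upper}(b),
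\begin{align*}
T^{5/4}\ell^{-3/4}\lesssim\int_E|g|
&\le\Big|\int\phi\Big(\frac{v-u}T\Big)g(v)dv\Big|+2\int_1^\infty\frac{|\lambda(y)|}{y^{3/2}}dy\\
&\lesssim\ell^{1/4}T^{-1/2}+\int_1^\infty\frac{|\lambda(y)|}{y^{3/2}}dy.
\end{align*}
Hence $T\lesssim\ell^{4/7}$ if $\lambda=0$, and $T\lesssim\ell^{3/5}$ in general.\qed

\subsection{Some results for local times}
Fix an even Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and with $\hat\varphi\ge0$ supported in $[-1,1]$. Then $\varphi\gg1$ on $[-1,1]$. Put $\varphi_\delta(z)=\varphi(z/\delta)/\delta$, $\delta_0=U^{-20}$, and
\[
L_\delta(a,J)=\int_J\varphi_\delta(g(v)-a)dv,\qquad L=L_{\delta_0}.
\]

\begin{lemma}\label{count}
Eventually the following holds for every dyadic interval $J=[\log x,\log x+1/2]$. Among the integers $n$ with $\log n\in J$, at most $O(\sqrt x(L(0,J)+U^{-2}))$ satisfy $\mc M(n)=0$, and at least $c\sqrt xL(0,J)-O(\sqrt xU^{-2})$ satisfy $\mc M(n-1)\mc M(n+1)<0$.
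\end{lemma}

\begin{proof}
The parity of $\mc M(n)$ is deterministic, and we consider only those $n$ for which it is even. For these,
\[
D_n:=1_{\mc M(n)=0}-\frac{2\varphi_{\delta_0}(g(\log n))}{\sqrt n}
=\frac1\pi\int_{-\pi/2}^{\pi/2}\big(1-\hat\varphi(\delta_0\sqrt n\,\theta)\big)e^{\ii\theta\mc M(n)}d\theta.
\]
Condition on $(f(p))_{p\le0.9x}$. The remaining part of $\mc M(n)$ is the simple random walk $\sum_{0.9x<p\le n}f(p)$, so $\EE|D_n|\ll\sqrt{U/x}$. If $n\le n'$ and $(n,n']$ contains $b$ primes, averaging over these primes first gives
\[
|\EE D_nD_{n'}|\ll\sqrt{U/x}\,\min\big((1+b)^{-1/2},(\delta_0\sqrt x)^{1/2}(1+b)^{-3/4}\big).
\]
If $n'-n\ge x^{0.6}$, then $b\gg(n'-n)/U$, and the sum of the minimum over these pairs is $O(x^{3/2}U^{-9})$. By Heath-Brown's bound and Cauchy--Schwarz, each value of $b$ arises from $O(x^{1.3})$ pairs. Splitting at $b=x^{0.3}$, the sum over the other pairs is therefore $O(x^{1.45})$.

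Thus $\EE(\sum c_nD_n)^2\ll xU^{-8}$ for any $c_n\in\{0,1\}$ determined by $(f(p))_{p\le0.9x}$. For a given rule defining $c_n$, it follows that eventually $|\sum c_nD_n|\le\sqrt xU^{-2}$ for all $J$. By \eqref{ltw}, $\varphi_{\delta_0}(g)$ varies by $O(U^{-2})$ on intervals of length $U^{-B}$, where $B=B(42)$. Taking $c_n=1$ gives the first claim.

For the second, call $n$ admissible if $\mc M(n)$ is even and $n,n+1$ are squarefree and composite. Since $3\sum_{p\ge3}p^{-2}<1$, a positive proportion of the $m\equiv2\pmod4$ in each interval of length $xU^{-B}$ have $m-1,m,m+1$ squarefree. One of $\mc M(m-1),\mc M(m)$ is then even, so a positive proportion of the $n$ in the interval are admissible.

Let $c_n=1$ when $n$ is admissible and $f(n)=f(n+1)$. For admissible $n$ the variables $f(n(n+1))$ are orthonormal. By Chebyshev's inequality, eventually $c_n=1$ for a positive proportion of $n$ in every interval of a partition into intervals of this length. Finally, $c_n=1$ and $\mc M(n)=0$ imply $\mc M(n-1)\mc M(n+1)=-1$.
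\end{proof}

\begin{lemma}\label{loc}
There is an absolute constant $C_1\ge1$ such that eventually, for all dyadic $J$ of length $h\in[1/U,1]$, all $|a|\le1$, and all powers of two $\delta\in[\delta_0,1]$,
\[
|L(a,J)-L_\delta(a,J)|\le\ell^{C_1}\sqrt h\,(\delta/\sqrt h)^{1/4},\qquad L(a,J)\le\ell^{C_1}\sqrt h.
\]
Moreover $L(0,J)\lesssim\ell^{3/4}$, uniformly in $J$.
\end{lemma}

\begin{proof}
Let $k\asymp\ell\log\ell$ be even. For $v_1<\dots<v_k$ in $J$, let $\nu$ have mass $\xi_i$ at $v_i$, and put $\Sigma(\xi)=Q(\nu)+ke^{-\ell^2}|\xi|^2$. We have $\hat\varphi(\delta_0\xi)-\hat\varphi(\delta\xi)\ll|\delta\xi|^{1/4}1_{|\xi|\le1/\delta_0}$. So \eqref{char} bounds the conditional $k$th moment of $L-L_\delta$ by
\[
\ell^{O(k)}\int_{v_1<\dots<v_k}\int_{\mathbb R^k}e^{-\Sigma(\xi)/2}\prod_i|\delta\xi_i|^{1/4}d\xi\,dv.
\]
By H\"older's inequality, the inner integral is at most $\ell^{O(k)}(\det\Sigma)^{-1/2}\prod_i(\delta^2(\Sigma^{-1})_{ii})^{1/8}$.

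Put $d_i=(v_i-v_{i-1})/h$, with $d_1=d_{k+1}=1$. Lemma \ref{var}(c), with a bump centred at $v_i$, gives
\[
\Sigma(\xi)\ge\ell^{-O(1)}h\min(d_i,d_{i+1})^{1.1}\xi_i^2.
\]
This bounds $(\Sigma^{-1})_{ii}$. When $\xi_{i+1}=\dots=\xi_k=0$, the minimum can be replaced by $d_i$, so $\det\Sigma\ge\ell^{-O(k)}\prod_ihd_i^{1.1}$. In the resulting bound each $1/d_i$ has exponent at most $0.55\cdot\frac32<1$. The moment is therefore at most $(\ell^{O(1)}\sqrt h(\delta/\sqrt h)^{1/4})^k$.

Markov's inequality and a union bound over $J$, $\delta$ and a grid of levels $a$ of mesh $U^{-50}$ prove the first estimate. The second follows on taking $\delta\asymp\sqrt h$ and enlarging $C_1$.

For the last claim take $h=1$ and $\delta\asymp\ell^{-4C_1}$. Apply \eqref{comp} and Lemma \ref{var}(b) with $\Gamma=\sqrt\kappa\,\mathbf B$, where $\kappa=\ell^{-1/2-\epsilon}$. This gives
\[
\EE(L_\delta(0,J)^k\mid\mc G_u)\le2\,k!\int_{0=v_0<v_1<\dots<v_k<1}\prod_{i=1}^k\frac{dv_i}{\sqrt{2\pi\kappa(v_i-v_{i-1})}}\le(Ck/\kappa)^{k/2}.
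\]
Hence eventually $L(0,J)\ll\sqrt{k/\kappa}\le\ell^{3/4+\epsilon}$ for all $J$.
\end{proof}

A passage from negative to positive values may leave very little local time at $0$. We next show that this can happen only at a very small set of levels. Say that an interval is \emph{crossed} if $g$ takes on it both a value above $\ell^{-2}$ and a value below $-\ell^{-2}$.

\begin{lemma}\label{por}
Fix $\epsilon>0$ and let $\ell^{0.7}\le T\le\ell^{0.9}$. Eventually every crossed interval $W$ with integer endpoints satisfies
\begin{equation}\label{thin}
\operatorname{meas}\{|a|\le\ell^{-3}:L(a,W)\le2e^{-T}\}\le\exp(-T\ell^{-\epsilon}).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\epsilon<1$. Put $\gamma=\epsilon/3$. Let $r\in[e^{-T/2},e^{-T/4}]$ be a power of $2$, and choose powers of $2$
\[
h\asymp\ell^{2C_1+1}r^2,\qquad h'\asymp\ell^{-12}r^2,\qquad\delta\asymp\ell^{-4C_1-9}\sqrt{h'}.
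\]
Cut each dyadic interval of length $h$ into pieces $J'$ of length $h'$, and set
\[
\mc E(J')=\int L_\delta(a,J')^2da=\int_{J'}\int_{J'}(\varphi_\delta*\varphi_\delta)(g(v)-g(v'))dv\,dv'.
\]
For $\ell^2$ pieces of one interval and a fixed integer $q$, the product $\prod\mc E(J')^q$ has the form required in \eqref{comp}. The measures $\nu$ involved have mass $0$ and satisfy $\|\nu\|\le\ell^{O(1)}h^{-1/2}$. By Lemma \ref{var}(b), we may take $\Gamma=\ell^{-\gamma/2}\mathbf B$. For this process the $\mc E(J')$ are independent, and each is at most the squared $L^2$ norm of the local time. By scaling, their $q$th moments are $O_q((\ell^{\gamma/2}h'^{3/2})^q)$. Taking $q$ large and using a union bound, we find that eventually fewer than $\ell^2$ pieces of any interval have $\mc E(J')>\ell^\gamma h'^{3/2}$.

Call a piece good if $\mc E(J')\le\ell^\gamma h'^{3/2}$ and $g$ oscillates on it by at most $\ell^\gamma\sqrt{h'}$. By Lemma \ref{upper}(c), each interval has at most $2\ell^2$ bad pieces. Let $K(J')$ be the convex hull of $g(J')$, and let $K^+(J')$ be its $\sqrt{h'}$-neighbourhood. The integral of $L_\delta(\cdot,J')$ over $K^+(J')$ is at least $3h'/4$. For a good piece, Cauchy--Schwarz then shows that
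\begin{equation}\label{goodlev}
L_\delta(a,J')\ge\ell^{-1}\sqrt{h'}
\end{equation}
on a subset of $K^+(J')$ of measure $\gg\ell^{-\gamma}\sqrt{h'}$.

Let $\mc A\subset[-\ell^{-2},\ell^{-2}]$ be a dyadic interval of length $r$. The jumps of $g$ are at most $e^{-U/2}$, so there is an interval $W'\subset W$ on which $g$ stays in $\mc A$ and traverses its middle half. If $J\subset W'$ is dyadic and $1/U\le|J|\le1$, then, with $3\mc A$ the concentric dilate,
\[
|J|/2\le\int_{3\mc A}L(a,J)da\le3r\ell^{C_1}|J|^{1/2}.
\]
Hence $W'$ is covered by two dyadic intervals of length $h$ in $W$. The hulls of their pieces cover the middle half of $\mc A$. By Lemma \ref{upper}(a), the bad pieces account for a length at most $4\ell^5\sqrt{h'}=o(r)$. We can thus select $\gg r/(\ell^\gamma\sqrt{h'})$ good pieces whose sets $K^+$ are disjoint and lie in $\mc A$. So \eqref{goodlev} holds, with some $J'\subset W$, for a proportion $\gg\ell^{-2\gamma}$ of $a\in\mc A$.

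Now $L_\delta(\cdot,J')$ is $\ell^{O(1)}$-Lipschitz, and by Lemma \ref{loc} it is within $\ell^{-2}\sqrt{h'}$ of $L(\cdot,J')$. Cut $\mc A$ into $N$ equal parts, for a suitable power of two $N=\ell^{O(1)}$. On a proportion $\gg\ell^{-2\gamma}$ of these parts we have $L(a,W)\ge\ell^{-2}\sqrt{h'}>2e^{-T}$ throughout. Repeat the argument inside each remaining part. The range of $r$ permits $\gg T/\log\ell$ repetitions, which proves \eqref{thin}.
\end{proof}

\subsection{Proof of the two inequalities in Theorem \ref{T1}}
Every sign change requires a zero. The upper bound thus follows by summing Lemma \ref{count} over $J$ and using the last claim of Lemma \ref{loc}.

For the lower bound let $\epsilon$ be small, and put
\[
k=\lceil\ell^{3/13}\rceil,\qquad D=\lceil\ell^{7/13+\epsilon}\rceil,\qquad T=4kD.
\]
Cut $[u,u+T]$, with $u$ an integer, into $4k$ blocks of length $D$, and keep every second block. Eventually at least $k$ of these are crossed. Otherwise let $E$ be the union of the middle halves of $k$ uncrossed blocks. Lemmas \ref{ball} and \ref{upper}(b) would give $T^{1/4}\ell^{-3/4}\lesssim\ell^{1/4}D^{-3/2}+\ell^{-2}$, whereas $T^{1/4}D^{3/2}\ge\ell^{1+\epsilon}$.

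Fix $k$ non-adjacent blocks $W_1,\dots,W_k$. Define $L$ for any path in $L^2[u,u+T]$ as for $g$. Let $\mc S$ be the set of paths such that every $W_i$ satisfies both $L(0,W_i)\le e^{-T}$ and \eqref{thin} with $\epsilon/2$ in place of $\epsilon$. Let $\mc S^+$ be the $U^{-50}$-neighbourhood of $\mc S$. We bound $\PP(g\in\mc S\mid\mc G_u)$ by shifting the level separately on each block.

For $\alpha\in[0,\ell^{-C}]^k$, let $b_\alpha$ equal $\alpha_i$ on $W_i$. We construct it, linearly in $\alpha$, from a smooth partition of unity at unit scale. If $C$ is large, Lemma \ref{var}(c) with $h=\ell$ gives
\[
\Big|\int b_\alpha\psi\Big|\le Q(\psi)^{1/2}+e^{-\ell^2/3}\|\psi\|_2\qquad(\psi\in L^2[u,u+T]).
\]
By the Hahn--Banach theorem there are $\theta_p$ with $\sum\theta_p^2\le1$ and $\|b_\alpha-\sum\theta_pa_p\|_2\le e^{-\ell^2/3}$.

Independently for each $p\in(x^{0.95},x^{1.01}]$, where $x=e^u$, replace $f(p)$ by the sign of $\theta_p$ with probability $|\theta_p|$. Call the new path $g^\alpha$. Conditionally on $\mc G_u$,
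\[
\EE\Big\|g^\alpha-g-\sum\theta_pa_p\Big\|_2^2\le4\sum|\theta_p|\|a_p\|_2^2\le x^{-1/3}.
\]
The law of the new signs has density $\prod(1+\theta_pf(p))$, whose second moment is at most $e$. So Cauchy--Schwarz gives
\begin{equation}\label{shift}
\PP(g\in\mc S\mid\mc G_u)\le\big(e\,\PP(g-b_\alpha\in\mc S^+\mid\mc G_u)\big)^{1/2}+x^{-1/4}.
\end{equation}

Fix a path $X$, and suppose that $X-b_{\alpha'}$ is within $U^{-50}$ of some $X_0\in\mc S$. If also $X-b_\alpha\in\mc S^+$, then $X_0$ satisfies $L(\alpha_i-\alpha_i',W_i)\le e^{-T}+U^{-9}\le2e^{-T}$ for each $i$. By \eqref{thin} for $X_0$, the set of such $\alpha$ has measure at most $\exp(-kT\ell^{-\epsilon/2})$. Averaging \eqref{shift} over $\alpha$ and using $kT\ge\ell^{1+\epsilon}$, we obtain
\[
\PP(g\in\mc S\mid\mc G_u)\le\exp(-\ell^{1+\epsilon/3}).
\]

Sum this over the $O(4^kU)$ choices of $u$ and of the blocks. By Lemma \ref{por}, eventually every window $[u,u+T]$ contains a block with $L(0,W)>e^{-T}$. Lemma \ref{count} then gives $V(e^{u+T}+1)\gg e^{u/2-T}/\ell$. Since $T\asymp\ell^{10/13+\epsilon}$ and $\epsilon$ is arbitrary, the lower bound follows.\qed

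\section{Proof of the sharpness of the exponents}

Here \emph{with high probability} (whp) means with probability tending to $1$ as $\ell\to\infty$. Events that hold whp occur infinitely often, almost surely. It therefore suffices to find, whp, one suitable window starting in $[U,2U]$.

We use Yurinskii's coupling \cite[Chapter 10, Theorem 10]{Po} in the following form. Consider a sum of independent centred vectors $\xi_n\in\mathbb R^d$ with $\beta=d\sum\EE|\xi_n|^3\le1$. It can be coupled with a Gaussian vector of the same covariance so that the two differ by $O(\beta^{1/5})$, outside an event of probability $O(\beta^{1/5})$.

\subsection{A model with independent phases}
Let $s=1/2+1/U+\ii t$ and $g_*(v)=e^{-v/U}g(v)$, so that $\int g_*(v)e^{-\ii tv}dv=F(s)/s$. For $1\le n\le U^{1/5}$ put
\[
t_n=nU^{-1/10},\qquad\mc B_n=[t_n,t_{n+1}-U^{-1/5}],\qquad z_n(u)=\frac1\pi\int_{\mc B_n}\frac{F(s)}se^{\ii tu}dt,
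\]
and $r_n=|z_n(u)|$. Let $u$ be uniform on $[U,2U]$ and the $\theta_n$ uniform on $[0,2\pi]$, independent of each other and of $f$. By Plancherel's theorem, $\EE r_n^2\ll U^{-1/10}/(1+t_n^2)$. Define
\[
X_{u,\theta}(v)=\re\sum_nz_n(u)e^{\ii(\theta_n+t_nv)}.
\]
Subscripts on $\EE$ indicate the variables being averaged.

\begin{lemma}\label{transfer}
For each $\ell$ one can couple $f$ with a copy $f^\circ$, equal to $f$ at the primes below $\exp(U^{1/4})$, with the following property. If $\Psi:L^2[0,\ell^2]\to[0,1]$ is $\ell^{O(1)}$-Lipschitz, possibly depending on $f$, then whp
\[
\EE_u\Psi(g_*^\circ(u+\cdot))=\EE_{u,\theta}\Psi(X_{u,\theta})+O(U^{-1/100}),
\]
where $g_*^\circ$ is formed from $f^\circ$.
\end{lemma}

\begin{proof}
We first show that translating $F$ slightly, by a different amount on each band $\mc B_n$, almost preserves its law.

Take a smooth non-decreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $\mc P$ be the set of primes with counting function $\lfloor\sum_{p\le y}\chi(U^{-1/4}\log p)\rfloor$, and put $S(t)=\sum_{p\in\mc P}f(p)p^{-s}$. The prime number theorem and repeated integration by parts give
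\[
K(\tau):=\sum_{p\in\mc P}p^{-1-2/U-\ii\tau}\ll U^{-A}\qquad(\tfrac12U^{-1/5}\le|\tau|\le U).
\]
The covariances of the real and imaginary parts of $S(t)$ and $S(t')$ are determined by $K(t\pm t')$. Fix $\tau_n\in[0,U^{-1/2}]$. Then the two fields on $\bigcup\mc B_n$ given on $\mc B_n$ by $S(t)$ and $S(t+\tau_n)$ have the same covariances up to $O(U^{-A})$.

Restrict both fields to a grid of mesh $U^{-4}$. By Yurinskii's theorem each couples, whp within $U^{-A}$, with a Gaussian vector. These two Gaussian vectors couple equally well, because $\|\Sigma_1^{1/2}-\Sigma_2^{1/2}\|\le\|\Sigma_1-\Sigma_2\|^{1/2}$ for covariance matrices. Sobolev's inequality gives $\sup_{[0,U]}|S'|\le U^3$ whp. We thus obtain a copy $f^\circ$, equal to $f$ outside $\mc P$, such that whp $S^\circ(t+\tau_n)=S(t)+O(1/U)$ on every $\mc B_n$.

On the bands and their translates,
\[
\log F(s)=S(t)+\sum_{p\notin\mc P}\log(1+f(p)p^{-s})+O(U^{-A}),
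\]
since the squares of the primes in $\mc P$ contribute $-K(2t)/2$. By the argument preceding \eqref{osc}, whp the last sum varies by at most $U^{-1/5}$ on every subinterval of $[0,U]$ of length $U^{-1/2}$. Hence $F^\circ(s+\ii\tau_n)=(1+O(U^{-1/5}))F(s)$ on every $\mc B_n$.

Now choose the $\tau_n$ uniformly, independently of each other and of $f$, and make this coupling given $\tau$. The part of $[0,\infty)$ outside the translated bands has measure $O(U^{-1/10})$ for $dt/(1+t^2)$. For $t\in\mc B_n$ and $0\le v\le\ell^2$, we have $e^{\ii(t+\tau_n)v}=e^{\ii t_nv}+O(\ell^2U^{-1/10})$. So Plancherel's theorem in $u$ and Markov's inequality give, whp,
\[
\EE_u\|g_*^\circ(u+\cdot)-X_{u,u\tau}\|_2^2\le\ell^{O(1)}U^{-1/10}.
\]

It remains to replace the phases $u\tau_n$ by $\theta_n$. Let $u'$ be an independent copy of $u$. Let $w(u,u')$ be the $L^1$ Wasserstein distance between the law of $(u\tau_1,u'\tau_1)$ modulo $2\pi$ and the uniform law. The Fourier coefficient of the former at $(m,m')\ne0$ is $O(\min(1,U^{1/2}/|mu+m'u'|))$, which has mean $O(\ell U^{-1/2})$. Approximating Lipschitz functions by Fej\'er means of order $U^{1/6}$, we get $\EE w\ll\ell U^{-1/6}$.

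Whp $f$ satisfies $\EE_u\sum r_n^2\le\ell$. Then $\sum r_n\le U^{7/60}$ outside a set of $u$ of probability $\ell U^{-1/30}$. Put $\Delta(u)=\Psi(X_{u,u\tau})-\EE_\theta\Psi(X_{u,\theta})$. For $u,u'$ outside that set, couple each pair $(u\tau_n,u'\tau_n)$ with a uniform pair. This gives
\[
|\EE_\tau\Delta(u)\Delta(u')|\le\ell^{O(1)}U^{7/60}w(u,u').
\]
Hence $\EE_\tau(\EE_u\Delta)^2\le\ell^{O(1)}U^{-1/30}$, and Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Some results for the amplitudes}
Fix a small $\epsilon>0$, put $d=\lceil10/\epsilon\rceil$, and let $A_0$ be a constant, large in terms of $\epsilon$. For $1\le T\le\ell^{4/7-10\epsilon}$ put
\[
i=\lceil\log(\ell^\epsilon T)\rceil,\quad\omega=e^{-i},\quad k=\lfloor\ell^{1-\epsilon}\rfloor,\quad\Lambda=\ell^{-1/4+\epsilon}T^{1/4},\quad\eta=\ell^{-3/4+3\epsilon}T^{1/4}.
\]
From now on, cells are the half-open cells of order $i$ in $[0,\ell^3]$, and $n\in I$ means $t_n\in I$. Set
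\[
m_I=\frac{\ell^{-1/2}\omega Z_i(t_I)}{1+t_I^2}.
\]
A cell is \emph{heavy} if $m_I\ge(\Lambda/k)^2$. An index $n$ is \emph{large} if $r_n>\ell^{-A_0}$, and \emph{small} otherwise. A cell is \emph{regular} if its large indices satisfy $\sum r_n^2\le\ell^{-2\epsilon}m_I$. An index is \emph{residual} if it lies in no heavy cell, or is large and lies in an irregular cell. By Lemma \ref{mass}(b), the cell $I_*=[0,\omega)$ has
\begin{equation}\label{m0}
m_{I_*}=\ell^{-1/2-3\epsilon+o(1)}T^{-3},
\end{equation}
so it is eventually heavy.

\begin{lemma}\label{amp}
With high probability in $(f,u)$ the following hold.
\begin{enumerate}
\item[(a)] There are at most $k$ heavy cells, $\sum r_n^2\le\ell$, and $I_*$ is regular.
\item[(b)] The residual indices satisfy $\sum r_n^2\le\ell^{-\epsilon}\eta^2$.
\item[(c)] If $I'$ is one of the $2d$ equal parts of a heavy cell $I$, then $\sum_{n\in I'}r_n^2\ge\ell^{-\epsilon}m_I$.
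\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{mom}, $\EE\sum m_I^{1/2}\lesssim\ell^{-1/4}\omega^{-1/4}$. So whp $\sum m_I^{1/2}\le\Lambda$, which bounds the number of heavy cells. Markov's inequality gives $\sum r_n^2\le\ell$ and shows that the indices beyond the last cell contribute at most $\ell^{-2}$.

Let $j_0=\lfloor\ell/30\rfloor$ and $j_1=\lfloor\ell/20\rfloor$. By the argument preceding \eqref{osc}, whp the factor of $F(s)$ coming from $p\le y_{j_1}$ is, on every $\mc B_n$, equal to $1+O(U^{-1/30})$ times its value at $1/2+\ii t_n$. Substituting this value in $z_n$ changes $r_n$ into $\tilde r_n$, where whp $\sum(r_n-\tilde r_n)^2\le U^{-1/20}$. Moreover $\tilde r_n^2=Z_{j_1}(t_n)w_n$, with $w_n$ independent of $\mc F_{j_1}$ and $\EE w_n\ll U^{-1/10}/(1+t_n^2)$.

Let $S_I=\sum_{n\in I}\tilde r_n^2$, and let $S_I^\sharp$ be the part with $\ell^{-A_0}/2<\tilde r_n\le\ell$. Whp the large indices of each $I$ have $\sum r_n^2\le2S_I^\sharp$. Tilt the probability measure by $Y=Z_{j_1}(t_n)/Z_{j_0}(t_n)$. Then $\log Y$ is a sum of independent bounded variables, of total variance $\gg\ell$ by \eqref{pnt}. By Berry--Esseen, it lies in any given interval of length $O(\log\ell)$ with probability $\lesssim\ell^{-1/2}$. Therefore
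\[
\EE(S_I\mid\mc F_{j_0})\ll b_I,\qquad\EE(S_I^\sharp\mid\mc F_{j_0})\lesssim\ell^{-1/2}b_I,\qquad b_I:=\sum_{n\in I}\frac{U^{-1/10}Z_{j_0}(t_n)}{1+t_n^2}.
\]
Whp $Z_{j_0}$ varies by a bounded factor between consecutive $t_n$. By \eqref{osc}, outside an $\mc F_{j_0}$-measurable event of probability $o(1)$, which we discard, we have $b_I\lesssim m_I\ell^{1/2}e^i\int_IZ_{j_0}/Z_i$ for all $I$. The last integral is independent of $\mc F_i$. Jensen's inequality and Lemma \ref{chaos} give, for fixed $0<q<1$,
\[
\EE(S_I^q\mid\mc F_i)\lesssim m_I^q,\qquad\EE((S_I^\sharp)^q\mid\mc F_i)\lesssim(\ell^{-1/2}m_I)^q.
\]
In particular $I_*$ is regular whp, which completes (a).

Take $q$ close to $1$. The cells that are not heavy satisfy $\sum m_I^q\le k(\Lambda/k)^{2q}$. By subadditivity of the $q$th power, whp they have $\sum S_I\le\ell^\epsilon\Lambda^2/k\ll\ell^{-2\epsilon}\eta^2$. Letting $q\to1$ in the second moment bound above, we also get
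\[
\EE\Big(\sum_I(S_I^\sharp)^{1/2}1_{2S_I^\sharp>\ell^{-2\epsilon}m_I}\Bigm|\mc F_i\Big)\lesssim\ell^{\epsilon-1/2}\Lambda=\ell^{-\epsilon}\eta.
\]
Markov's inequality now gives (b).

For (c), fix an integer $d'>12/\epsilon$. In each $I'$ take $d'$ equally spaced interior points $t^{(b)}$, and put
\[
\psi_b(v)=\omega\,\varphi\big(c\omega(v-\ell^2/2)\big)\cos(t^{(b)}v)1_{[0,\ell^2]}(v),
\]
with $c>0$ small in terms of $d$ and $d'$. On $t\ge0$, and up to $O(\ell^{-A})$, the $\hat\psi_b$ are bounded bumps with disjoint supports in $I'$. Each has modulus $\gg1$ on an interval of length $\gg\omega$.

For fixed $u$, Lemmas \ref{var}(a) and \ref{mass}(a), with \eqref{osc}, show that the measure representing $g\mapsto\sum_b\xi_b\psi_b(g_*(u+\cdot))$ has $Q\gtrsim m_I|\xi|^2$. Apply \eqref{char} to
\[
\prod_b\varphi\Big(\frac{\psi_b(g_*(u+\cdot))}{2\ell^{-\epsilon/4}\sqrt{m_I}}\Big).
\]
Its conditional mean is $O(\ell^{-\epsilon d'/6})=O(\ell^{-2})$. So whp every $I'$ has $\max_b|\psi_b(g_*(u+\cdot))|\ge2\ell^{-\epsilon/4}\sqrt{m_I}$.

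The same is true of $f^\circ$, which has the same $m_I$. By Lemma \ref{transfer} with a Lipschitz cutoff, whp every $I'$ has $\max_b|\psi_b(X_{u,\theta})|\ge\ell^{-\epsilon/4}\sqrt{m_I}$. On the other hand, Hoeffding's inequality in $\theta$ shows that whp all these quantities are at most $(\log\ell)(\sum_{n\in I'}r_n^2+\ell^{-A})^{1/2}$. This proves (c).
\end{proof}

Fix $(f,u)$ satisfying \eqref{m0} and the conclusions of Lemma \ref{amp}. Let $\mc R$ be any set of small indices in $I_*$ with
\[
\varsigma^2:=\sum_{n\in\mc R}r_n^2\le\ell^{-2\epsilon}m_{I_*}.
\]
By (a) and (c), we can prescribe $\varsigma^2$ in this range to within $\ell^{-2A_0}$. Write $X_{u,\theta}=X_1+X_2+X_3$, where $X_1$ comes from $\mc R$, $X_2$ from the residual indices, and $X_3$ from the others. As functions of $\theta$ these are independent. Norms below are those of $L^2[0,T]$.

\begin{lemma}\label{cancel}
We have $\PP_\theta(\|X_3\|\le\ell^{-6})\ge\ell^{-O(k)}$.
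\end{lemma}

\begin{proof}
By independence, it suffices to show that each heavy cell $I$ contributes a function of norm at most $2\ell^{-8}$ with probability at least $\ell^{-O(1)}$. By Taylor's formula, this contribution is
\[
\re\Big(e^{\ii t_Iv}\sum_{0\le b<d}\frac{(\ii\omega v)^b}{b!}Y_b\Big)+R(v),\qquad Y_b=\sum_nz_n(u)e^{\ii\theta_n}\Big(\frac{t_n-t_I}\omega\Big)^b,
\]
where $n$ runs over the indices of $X_3$ in $I$. Here $R$ is a sum of independent symmetric terms whose squared norms total at most $\ell T(\omega T)^{2d}\le\ell^{-18}$. Hoeffding's inequality in Hilbert space gives $\PP(\|R\|>\ell^{-8})\le e^{-\ell}$. It remains to show that $Y\in\mathbb C^d$ satisfies $|Y|\le\ell^{-9}$ with probability at least $\ell^{-O(1)}$.

By Yurinskii's theorem, we may replace the part of $Y$ coming from small indices by a Gaussian vector, with errors $O(\ell^{(1-A_0)/5})$. Its covariance is $O(\ell)$. If $I$ is irregular, there are no other indices, and the claim follows.

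Suppose that $I$ is regular. In each of its $2d$ parts, the small indices outside $\mc R$ have $\sum r_n^2\ge\frac12\ell^{-\epsilon}m_I$. A non-zero polynomial of degree less than $d$ cannot have a zero in each of $2d$ equal closed parts of $[0,1]$. By compactness, the least eigenvalue of the covariance is therefore $\gg\ell^{-\epsilon}m_I$. With probability at least $1/2$, the large indices contribute a vector of squared length $O(\ell^{-2\epsilon}m_I)$. The Gaussian density is at least $\ell^{-O(1)}$ within $\ell^{-9}$ of the negative of this vector, and the claim follows again.

In both cases the exponent does not depend on $A_0$, so the coupling errors are harmless when $A_0$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(ii)}
Take $T=\ell^{4/7-10\epsilon}$ and $\varsigma^2\asymp\ell^{-2\epsilon}m_{I_*}$. By \eqref{m0},
\[
\varsigma^2k/\eta^2\gg\ell^{2-13\epsilon}T^{-7/2}\to\infty.
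\]
Split $\mc R$ into $k$ groups, each with $\sum r_n^2\asymp\varsigma^2/k$. By Berry--Esseen, each group contributes at least $\varsigma/\sqrt k$ to $X_1(0)$ with probability $\gg1$. So $X_1(0)\ge\varsigma\sqrt k$ with probability at least $e^{-O(k)}$. By the inequalities of Hoeffding and Jensen, $\int_0^T|X_1'|$ is subgaussian with parameter $O(\varsigma\omega T)$. It therefore exceeds $\frac12\varsigma\sqrt k$ with probability $O(\exp(-ck\ell^{2\epsilon}))$. Thus $X_1\ge2\eta$ on $[0,T]$ with probability at least $e^{-O(k)}$.

Lemma \ref{amp}(b) and Hoeffding's inequality give $\|(|X_2|-\eta)_+\|\le\ell^{-6}$ with probability at least $1/2$. Together with Lemma \ref{cancel}, this yields
\[
\PP_\theta\big(\|(\eta-X_{u,\theta})_+\|\le2\ell^{-6}\big)\ge\ell^{-O(k)}=U^{-o(1)}.
\]
Whp in $f$, this holds for at least half of all $u$. Apply Lemma \ref{transfer} with a Lipschitz cutoff, and recall that $f^\circ$ has the law of $f$. We conclude that whp there is $u\in[U,2U]$ with $\|(\eta-g_*(u+\cdot))_+\|\le3\ell^{-6}$.

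If $g(v)\le0$ for some $v\in[u,u+T]$, Lemma \ref{upper}(a) gives $g_*\le\eta/2$ within $\ell^{-8}$ of $v$. The norm would then be at least $\ell^{-5}$. Hence $g>0$ on $[u,u+T]$. The negative case follows from the symmetry of $X_{u,\theta}$.\qed

\subsection{End of the proof of Theorem \ref{T1}}
Take $T=1$ and $\varsigma\asymp\eta=\ell^{-3/4+3\epsilon}$, as \eqref{m0} permits. Let $\delta\asymp\ell^{-4C_1}$ be a power of $2$, and put
\[
\Phi(X)=\int_0^1\big(1-e^3|X(v)|/\delta\big)_+dv.
\]
By Lemmas \ref{amp}(b) and \ref{cancel}, $\|X_2+X_3\|\le\eta$ with probability at least $U^{-o(1)}$. On this event $|X_2+X_3|\le2\eta$ on at least half of $[0,1]$. For each $v$, $X_1(v)$ has variance $\varsigma^2/2$ and summands of size at most $\ell^{-A_0}$. By Berry--Esseen, the mean of $\Phi(X_{u,\theta})$ given $X_2$ and $X_3$ is then $\gg\delta/\eta$. Since $\Phi\le1$, it follows that
\[
\PP_\theta(\Phi(X_{u,\theta})\ge c\delta/\eta)\ge U^{-o(1)}.
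\]

As before, Lemma \ref{transfer} gives, whp, some $u\in[U,2U]$ with $\Phi(g_*(u+\cdot))\gg\delta/\eta$. Then $|g|\le\delta$ on a subset of $[u,u+1]$ of measure $\gg\delta/\eta$. So $L_\delta(0,J)\gg1/\eta$ for some dyadic $J$ of length $1/2$ meeting $[u,u+1]$. Lemmas \ref{loc} and \ref{count} give $V(e^{u+2})\gg e^{u/2}\ell^{3/4-3\epsilon}$, as required.\qed

\section{The lower envelope of the number of sign changes}\label{S4}

Our results leave one exponent undetermined. Apply the upper bound of Theorem \ref{T1} at the left endpoint of an interval from Theorem \ref{T2}(ii). At its right endpoint $x$ we then have $V(x)\le\sqrt x\exp(-(\log\log x)^{4/7-2\epsilon})$. Let $\vartheta$ be the infimum of those $\theta$ for which, almost surely, $V(x)\ge\sqrt x\exp(-(\log\log x)^\theta)$ for all large $x$. We have shown that
\[
4/7\le\vartheta\le10/13.
\]

\noindent\textit{Question.} What is the value of $\vartheta$?

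\end{document}
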